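\documentclass[reqno,11pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T^3}
\newcommand{\p}{\partial}
\newcommand{\ls}{\lesssim}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bj}{\mathbf j}
\newcommand{\bk}{\mathbf k}
\newcommand{\len}[1]{\mathcal H^1\llcorner #1}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
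\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Curvature flow of line defects from kinetic and particle models]
{Vortex and disclination lines in mean-field kinetic models: motion by curvature and the limit from spin systems with Kac interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive motion by curvature in codimension two from kinetic equations and stochastic spin systems in three space dimensions. The models are plane rotators and the Doi--Onsager model of rod-like molecules, at a fixed temperature in the ordered phase, with an arbitrary nonnegative radial Schwartz kernel. For rotators with any data of logarithmic energy, the limiting energy splits into a heat flow and a rectifiable Brakke flow of curves, globally in time. For both models, well-prepared line defects follow the curve shortening flow as long as it is smooth, with a mobility determined by a generalized collision invariant. The same conclusions hold for $n^3$ spins with interaction range $R$ when $R\ll n\le R^{7/4}$. The main tool is a monotonicity formula for the nonlocal free energy.
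\end{abstract}

\maketitle

\section{Introduction}

\subsection{Backgrounds}
Ordered media with a continuous symmetry contain line defects, such as the vortex lines of planar magnets and the disclination lines of nematic liquid crystals. In dissipative dynamics these lines are expected to move with a velocity proportional to their curvature. We are concerned with deriving this law, and its coefficient, from the interaction between individual spins or molecules.

For interfaces the problem was solved thirty years ago. De Masi, Orlandi, Presutti and Triolo \cite{DOPT1,DOPT2} obtained mean curvature flow from the Ising model with Kac interaction, and Katsoulakis and Souganidis \cite{KS} went past singularities. Their analysis relies on a comparison principle, which is not available for vector spins.

In codimension two the theory has been developed for the Ginzburg--Landau equation. Smooth flows were obtained by Lin \cite{Lin} and Jerrard--Soner \cite{JS1}. Convergence to a Brakke flow \cite{Br} was proved under a density assumption by Ambrosio--Soner \cite{AS}, in three dimensions by Lin--Rivi\`ere \cite{LR}, and in general by Bethuel--Orlandi--Smets \cite{BOS}. The closest nonlocal result known to us is that of Laux--Yip \cite{LY}, who obtain smooth flows of filaments from a time-discrete scheme of Gaussian convolution and projection. Static vortices of convolution energies were studied by Solci \cite{So}.

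At the kinetic level, Wang--Zhang--Zhang \cite{WZZ} derived smooth solutions of the Ericksen--Leslie system from the Doi--Onsager equation, and Liu--Wang \cite{LW} derived weak solutions of the harmonic map heat flow. Minimizers were studied by Canevari--Taylor \cite{CT}. In these works the rescaled energy is bounded, which excludes line defects. To our knowledge, motion by curvature of line defects has not previously been derived from a kinetic equation or from a stochastic spin system.

Two difficulties separate this problem from the Ginzburg--Landau theory. First, the energy is nonlocal on the scale of the defect core, so the usual monotonicity formulas do not apply. Second, the order parameter satisfies no closed equation, and its mobility in the core differs from its mobility in the bulk. We prove a monotonicity formula at fixed time, valid for every kernel in our class. It shows that the cores carry a negligible part of the energy, even for ill-prepared data. Outside the cores, the generalized collision invariants of Degond--Motsch \cite{DM} identify the energy flux and give the sharp lower bound on the dissipation.

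\subsection{The kinetic model}
Let $d\omega$ be the uniform probability measure on a sphere $\Sigma$, and let $\Phi$ map $\Sigma$ to a Euclidean space $E$. We consider two cases.
\begin{itemize}
\item[(XY)] $\Sigma=\mathbb S^1$, $E=\R^2$, $\Phi(\omega)=\omega$, and $\beta>2$.
\item[(MS)] $\Sigma=\mathbb S^2$, $E$ is the space of symmetric traceless $3\times3$ matrices, $\Phi(\omega)=\omega\otimes\omega-\frac13I$, and $\beta$ exceeds the isotropic--nematic transition value $\beta_c\approx6.81$.
\end{itemize}
For $h\in E$ put
\[
\Psi(h)=\log\int_\Sigma e^{h\cdot\Phi}d\omega,\qquad M_h=e^{h\cdot\Phi-\Psi(h)},\qquad
\cL_h=\Delta_\omega+\nabla_\omega(h\cdot\Phi)\cdot\nabla_\omega .
\]
The gradient $\Psi'$ is a diffeomorphism from $E$ onto the interior $\mathcal O$ of the convex hull of $\Phi(\Sigma)$. With $\Psi^*$ the Legendre transform, let $V(u)=\Psi^*(u)-\frac\beta2|u|^2-c_0$, where $c_0$ is chosen so that $\min V=0$. It is known that, for some $s_*\in(0,1)$,
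\begin{equation}\label{vacuum}
\cN:=\{V=0\}=s_*\Phi(\Sigma),\qquad V''\text{ is positive definite on the normal spaces of }\cN .
\end{equation}
For (XY) this follows from the strict concavity of the Bessel quotient $I_1/I_0$. For (MS) see \cite{FS,LZZ} and \cite[Proposition 4.2]{LWZ}. Thus $\cN$ is a circle or a projective plane.

Let $K\ge0$ be a radial Schwartz function on $\R^3$ with $\int K=1$, and let $K_\eps=\eps^{-3}K(\cdot/\eps)$. Fix any $T>0$. The probability density $f(t,x,\cdot)$ of orientations at $x\in\T=\R^3/\mathbb Z^3$ solves
\begin{equation}\label{kin}
\begin{cases}
\eps^2\p_tf=\Delta_\omega f-\dv_\omega\big(f\,\nabla_\omega[(h+\eps^2r)\cdot\Phi]\big),\qquad f|_{t=0}=f_0^\eps,\\[3pt]
h=\beta K_\eps*m,\qquad m=\int_\Sigma\Phi f\,d\omega .
\end{cases}
\end{equation}
The main case is $r=0$. Then \eqref{kin} is the mean-field equation of plane rotators, or the Doi--Onsager equation with Maier--Saupe potential and no fluid. A continuous external field $r=r^\eps(t,x)$ is included for the application to particles. We take $f_0^\eps$ smooth and positive. For given $h$ the equation is linear and parabolic in $\omega$, and $h$ is bounded a priori, so a contraction argument gives a unique classical solution on $[0,T]$.

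Write $\delta_zv(x)=\eps^{-1}(v(x+\eps z)-v(x))$. The free energy density and the order parameter of the local equilibrium are
\[
e=\frac1{\eps^2}\Big(\int_\Sigma f\log f\,d\omega-\frac\beta2|m|^2-c_0\Big)+\frac\beta4\int_{\R^3}K(z)|\delta_zm|^2dz,
\qquad u=\Psi'(h)=\int_\Sigma\Phi M_h\,d\omega .
\]
The bracket is at least $V(m)$, so $e\ge0$. We put $\lambda=|\log\eps|$ and $\mu^\eps_t=\lambda^{-1}e(t,x)\,dx$, and assume
\begin{equation}\label{data}
\sup_\eps\mu_0^\eps(\T)<\infty,\qquad \int_0^T\!\!\int_{\T}|r|^2\,dx\,dt=o(\lambda).
\end{equation}

\begin{definition}[after \cite{DM}]\label{GCI}
The generalized collision invariant $\psi_h:\Sigma\to E$ is the solution of
\[
-\cL_h\psi_h=\Phi-\Psi'(h),\qquad \int\psi_hM_h\,d\omega=0 .
\]
The symmetric operator $\mathsf B(h)$ on $E$ is defined by
\[
\mathsf B(h)Y\cdot Y'=\int\nabla_\omega(\psi_h\cdot Y)\cdot\nabla_\omega(\psi_h\cdot Y')M_h\,d\omega
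=\int\big((\Phi-\Psi'(h))\cdot Y\big)(\psi_h\cdot Y')M_h\,d\omega .
\]
\end{definition}

Both depend smoothly on $h$. For $\bar u\in\cN$, the operator $\mathsf B(\beta\bar u)$ commutes with the orthogonal symmetries fixing $\bar u$. Under this group $T_{\bar u}\cN$ is irreducible and occurs only once in $E$. Hence $\mathsf B(\beta\bar u)$ acts on $T_{\bar u}\cN$ as a number $b>0$, independent of $\bar u$. The mobility $\gamma$ and the line tension $\sigma$ are
\begin{equation}\label{coef}
\kappa=\frac16\int|z|^2K\,dz,\qquad \gamma=\frac{\kappa}{\beta b},\qquad \sigma=\frac{\beta\kappa L_*^2}{4\pi}.
\end{equation}
Here $L_*$ is the length of a shortest noncontractible loop in $\cN$. It equals $2\pi s_*$ for (XY) and $\sqrt2\pi s_*$ for (MS). For (XY), integrating the equation for $\psi_h$ gives $\gamma=\beta\kappa s_*^2/(1-I_0(\beta s_*)^{-2})$.

As in \cite{AS}, we describe the limit by a measure together with a matrix field, which plays the role of the tangent projection. For a symmetric matrix $A\le I$ with $\tr A=1$ and for $H\in\R^3$, set
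\[
|H|_A^2=\sup_{X\in\R^3}\big(2H\cdot X-X\cdot(I-A)X\big)\ \ge\ \tfrac12|H|^2 .
\]
If $A$ is the projection onto a line, this equals $|H|^2$ when $H$ is normal to the line, and $+\infty$ otherwise.

\begin{theorem}[Global convergence]\label{thm1}
Assume \eqref{data}. Every sequence $\eps\to0$ has a subsequence along which $\mu_t^\eps\rightharpoonup\mu_t$ for all $t\in[0,T]$, and the following hold.

{\rm(i)} There are a measurable field of symmetric matrices $A\le I$ with $\tr A=1$ and a vector field $H\in L^2(d\mu_tdt)$ such that $\dv(A\mu_t)=H\mu_t$ for a.e.\ $t$, and
\begin{equation}\label{brakke}
\int\chi\,d\mu_{t}\,\Big|_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int\big(\p_t\chi+\gamma H\cdot\nabla\chi-\gamma\chi|H|_A^2\big)\,d\mu_t\,dt
\end{equation}
for all smooth $\chi(t,x)\ge0$ and all $0\le t_1<t_2\le T$.

{\rm(ii)} In case {\rm(XY)}, for $0<t<T$,
\[
\mu_t=\tfrac12\beta\kappa s_*^2|\bj|^2dx+\nu_t,\qquad \p_t\bj=\gamma\Delta\bj,\qquad\curl\bj=0,
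\]
where $\bj$ is smooth and $(\nu_t)$ is a Brakke flow of curves with mobility $\gamma$. That is, $\nu_t\ge0$ satisfies \eqref{brakke} for $0<t_1<t_2<T$, and for a.e.\ $t$ it is $1$-rectifiable, with tangent projection $A$, generalized curvature $H$, and $|H|_A=|H|$. For a.e.\ $t$ its support has finite length, and its density is bounded below by a positive constant depending only on $K$ and $\beta$.
\end{theorem}

A loop with values close to $\cN$ is called \emph{nontrivial} if its projection onto $\cN$ is not contractible.

\begin{theorem}[Smooth flows]\label{thm2}
Consider {\rm(XY)} or {\rm(MS)} under \eqref{data}. Let $\Gamma_t\subset\T$, $0\le t\le T$, be a smooth family of finite disjoint unions of embedded closed curves, with curvature vector $\bk$ and normal velocity $\gamma\bk$. Assume that
\begin{enumerate}
\item[(a)] every weak limit of $\mu_0^\eps$ is at most $\sigma\len{\Gamma_0}$;
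\item[(b)] $\dist(u(0,\cdot),\cN)\to0$ locally uniformly off $\Gamma_0$, and on each sufficiently small normal circle around $\Gamma_0$ the loop $u(0,\cdot)$ is nontrivial for small $\eps$.
\end{enumerate}
Then $\mu_t^\eps\rightharpoonup\sigma\len{\Gamma_t}$ for every $t\in[0,T)$.
\end{theorem}

\subsection{The limit from the particle model}
Place a spin $\omega_i\in\Sigma$ at each point $x_i$ of $n^{-1}\mathbb Z^3/\mathbb Z^3$. Extend the configuration periodically and define the empirical field
\[
h_n(t,x)=\frac\beta{n^3}\sum_{x_i\in n^{-1}\mathbb Z^3}K_\eps(x-x_i)\Phi(\omega_i(t)).
\]
The spins follow the diffusion on $\Sigma^{n^3}$ with generator $\eps^{-2}\sum_i\cL_{h_n(x_i)}$, where the $i$-th term acts on $\omega_i$. This is the reversible Langevin dynamics of the XY or Maier--Saupe model with Kac interaction. Its range in lattice units is $R=n\eps$. We observe the system through the random measure
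\[
\varrho^\eps=\frac{\kappa}{2\beta\lambda}|\nabla h_n|^2\,dx\,dt .
\]

\begin{theorem}[Particle limit]\label{thm3}
Let $\eps\to0$ with $R\ge\eps^{-4/3}$, all systems being realized on one probability space. Let the initial spins be independent with laws $f_0^\eps(x_i,\omega)d\omega$. Assume $\sup_\eps\mu_0^\eps(\T)<\infty$ and $|\nabla_x^lf_0^\eps|\le C\eps^{-l}$ for $l=0,1,2$.

Then every sequence has a deterministic subsequence along which, almost surely, $\varrho^\eps$ is bounded and each of its limit points is of the form $\mu_t\,dt$, with $(\mu_t)$ as in Theorem \ref{thm1}. If the data satisfy the assumptions of Theorem \ref{thm2}, then $\varrho^\eps\rightharpoonup\sigma(\len{\Gamma_t})\,dt$ in probability.
\end{theorem}

\begin{remark}
Admissible data exist whenever $\Gamma_0$ bounds an embedded oriented surface. Take a smooth map $\alpha:\T\setminus\Gamma_0\to\R/2\pi\mathbb Z$ which, near $\Gamma_0$, is a polar angle in the normal planes. Put $\mathbf n=(\cos\alpha,\sin\alpha)$ for {\rm(XY)} and $\mathbf n=\pm(\cos\frac\alpha2,\sin\frac\alpha2,0)$ for {\rm(MS)}. Let $f_0^\eps=M_{h_0}$, where $h_0$ is $\beta s_*\Phi(\mathbf n)$ cut off smoothly within distance $\eps$ of $\Gamma_0$. Outside this tube $m=s_*\Phi(\mathbf n)$, which gives {\rm(b)}. The tube contributes $O(1)$ to the potential energy and to $\int|\nabla m|^2$, so {\rm(a)} follows from Jensen's inequality applied to $\delta_zm$.
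\end{remark}

Section \ref{s2} reduces \eqref{kin} to a nonlocal elliptic equation with a square integrable force. Section \ref{s3} proves the monotonicity formula and its consequences. Theorems \ref{thm1}, \ref{thm2} and \ref{thm3} are proved in Sections \ref{s4}, \ref{s5} and \ref{s6}. The stress tensor is computed in the appendix.

\medskip\noindent{\bf Notations.}
We write $\ls$, $\gtrsim$, $\sim$ for bounds with constants independent of $\eps$. Repeated indices are summed and $p_i=\p_iu$. Functions on $\T$ are extended periodically. For a kernel $G$ we put $G_\eps=\eps^{-3}G(\cdot/\eps)$ and $\hat G(\xi)=\int e^{-iz\cdot\xi}G\,dz$. In $\R^2$, $u\times v=u^\perp\cdot v$. Given a centre $x_0$,
\[
\varphi_\rho(x)=\big(1+|x-x_0|^2/\rho^2\big)^{-3}.
\]
Integrals with this weight are over $\R^3$.

\section{A Priori Estimates for the Kinetic Equation}\label{s2}

We introduce
\begin{gather*}
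\zeta=\eps^{-2}\nabla_\omega\log\frac f{M_h},\qquad D=\int f|\zeta|^2d\omega,\qquad g=\frac{m-u}{\eps^2},\qquad F=\beta K_\eps*g,\\
w=\eps^{-2}V(u),\qquad e_0=|\nabla u|^2+w .
\end{gather*}
Since $h$ is bounded, $u$ stays in a fixed compact convex subset of $\mathcal O$ containing $\cN$. On this set $V$ is smooth, $V\sim\dist(\cdot,\cN)^2$ and $|V'|^2\ls V$. Also $|\nabla u|\sim|\nabla h|$ and $|\nabla^lu|\ls\eps^{-l}$.

\begin{proposition}
Pointwise in $(t,x)$,
\begin{gather}
\|f-M_h\|^2_{L^1_\omega}\ls\int f\log\frac f{M_h}\,d\omega\ls\eps^4D,\qquad |g|^2\ls D,\qquad|\p_tm|^2\ls D+|r|^2,\qquad e_0\ls e,\label{point}\\
\eps^{-2}V'(u)+\beta\eps^{-2}(u-K_\eps*u)=F.\label{ell}
\end{gather}
For smooth $\chi(t,x)$,
\begin{equation}\label{local}
\frac d{dt}\int\chi e=\int(e\,\p_t\chi-\chi D)-\frac\beta2\iint K(z)\,\delta_z\chi\;\delta_zm\cdot\p_tm\,dz\,dx+O\Big(\int|\chi||r|\sqrt D\Big).
\end{equation}
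Under \eqref{data},
\begin{equation}\label{bound}
\sup_{t\le T}\int e+\int_0^T\!\!\int\big(D+|\p_tm|^2+|\p_tu|^2+\eps^2|\p_t\nabla u|^2\big)\ls\lambda .
\end{equation}
\end{proposition}

\begin{proof}
\step{Step 1. Pointwise relations.}
The first chain in \eqref{point} is Pinsker's inequality followed by the logarithmic Sobolev inequality for $M_h$, whose constant is uniform for bounded $h$. It implies the bound on $g$. The bound on $\p_tm$ follows from
\begin{equation}\label{kin2}
\p_tf=\dv_\omega\big(f\zeta-f\nabla_\omega(r\cdot\Phi)\big).
\end{equation}
Since $K\ge0$, Taylor's formula gives $|\nabla K(z)|^2\ls K(z)\big(K(z)+\sup_{B_1(z)}|\nabla^2K|\big)$. Hence $|\nabla h|=\beta|\int\nabla K\otimes\delta_zm\,dz|\ls\sqrt e$. Moreover $\dist(m,\cN)^2+|K_\eps*m-m|^2\ls\eps^2e$, and $\Psi'(\beta\bar u)=\bar u$ on $\cN$. Thus $w\ls e$. Equation \eqref{ell} restates $V'(u)=h-\beta u$.

\step{Step 2. Energy identity.}
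By the symmetry of $K$,
\[
\frac\beta2\iint K\chi\,\delta_zm\cdot\delta_z\p_tm=\frac\beta{\eps^2}\int\chi\,(m-K_\eps*m)\cdot\p_tm-\frac\beta2\iint K\,\delta_z\chi\,\delta_zm\cdot\p_tm .
\]
Adding the derivative of the potential part of $e$ to the first term on the right gives $\eps^{-2}\iint\chi\,\p_tf\log(f/M_h)\,d\omega\,dx$. Now \eqref{kin2} yields \eqref{local}. The choice $\chi=1$ and the identity $\p_th=\beta K_\eps*\p_tm$ give \eqref{bound}.
\end{proof}

\section{A Priori Estimates Uniformly in $\eps$}\label{s3}

In this section the time is fixed. We call it \emph{$\Lambda$-regular}, with $\Lambda\ge1$, if $\int_{\T}(e+D)\le\Lambda\lambda$. At such a time $\int_{\T}|\eps^l\nabla^lF|^2\ls\Lambda\lambda$ for $l=0,1,2$. Implicit constants in this section depend only on $K$ and $\beta$. Define
\begin{gather*}
\theta(x_0,\rho)=\frac1\rho\int\varphi_\rho e_0,\qquad\vartheta(x_0,\rho)=\frac1\rho\int\varphi_\rho w,\\
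q=w+\eps^2|\nabla^2u|^2+\eps^2|\nabla u|^4+|V''(u)\nabla u|^2 .
\end{gather*}

\begin{lemma}[Uniform estimates]\label{key}
There are constants $C_0,\eta>0$, depending only on $K$ and $\beta$, such that at any $\Lambda$-regular time the following hold for $x_0\in\T$ and $C_0\eps\le\rho\le1$.
\begin{enumerate}
\item[(a)] There is a function $\cM(x_0,\rho)$, of class $C^1$ in $\rho$, with
\[
\cM\sim\theta+\Lambda\lambda\sqrt\rho,\qquad\rho\,\p_\rho\cM\gtrsim\vartheta .
\]
In particular $\theta\ls\Lambda\lambda$.
\item[(b)] $\rho^{-1}\int\varphi_\rho q\ls\vartheta+\Lambda\lambda\eps^2\rho^{-2}$.
\item[(c)] For fixed $\Lambda$, $\int_{\T}w=o(\lambda)$, uniformly over all $\Lambda$-regular times.
\item[(d)] In case {\rm(XY)}, if $\eps<\eps_0(\Lambda)$ and $\cM(x_0,\eps^{1/4})\le\eta\lambda$, then $|u(x_0)|>s_*/2$.
\end{enumerate}
\end{lemma}

We use two elementary bounds throughout. Let $|G|$ have finite moments of all orders, let $\eps\le\rho$, and let $|a|+\rho|\nabla a|\ls\varphi_\rho^{1/2}$. Since $\varphi_\rho(x+\eps z)\ls(1+|z|)^6\varphi_\rho(x)$,
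\begin{equation}\label{comm}
\int\varphi_\rho|G_\eps*v|^2\ls\int\varphi_\rho|v|^2,\qquad
\|a\,G_\eps*v-G_\eps*(av)\|_{L^2(\R^3)}^2\ls\frac{\eps^2}{\rho^2}\int\varphi_\rho|v|^2 .
\end{equation}

\subsection{The monotonicity formula}
By Newton's theorem, the kernel
\[
N(z)=\frac1{4\pi}\int K(y)\Big(\frac1{|z|}-\frac1{|y|}\Big)_+dy
\]
satisfies $|\xi|^2\hat N=1-\hat K$. Both $N$ and $|\nabla N|$ have finite moments of all orders. Equation \eqref{ell} becomes
\begin{equation}\label{ell2}
\eps^{-2}V'(u)-\beta\Delta N_\eps*u=F .
\end{equation}
Put $P=\dv(zN)$, so that $\hat P=-\xi\cdot\nabla\hat N$. Since $K$ is radial in $\R^3$,
\[
\hat N(\xi)=\int K(z)|z|^2\phi(|z||\xi|)\,dz,\qquad\phi(s)=\frac{s-\sin s}{s^3},\qquad\phi'(s)=\frac{3\sin s-s(2+\cos s)}{s^4}.
\]
We have $\phi'\le0$. This is the Cusa--Huygens inequality, and it holds because the derivative of $s-\frac{3\sin s}{2+\cos s}$ is $\big(\frac{1-\cos s}{2+\cos s}\big)^2$. Therefore
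\begin{equation}\label{signs}
\hat P\ge0,\qquad\hat N\gtrsim(1+|\xi|^2)^{-1}\gtrsim|\hat K|^2,\qquad\int N=\kappa,\qquad\int P=0 .
\end{equation}
Define the stress tensor and an auxiliary energy density by
\[
\mathsf T_{ik}=\Big(w+\frac\beta2p_l\cdot N_\eps*p_l\Big)\delta_{ik}-\beta\,p_k\cdot\Big(N-\frac P2\Big)_\eps*p_i,\qquad
\mathcal E=w+\frac\beta2p_l\cdot(N+P)_\eps*p_l .
\]
Then $\tr\mathsf T=\mathcal E+2w$. In Appendix \ref{app} we show that
\begin{equation}\label{stress}
\int\mathsf T_{ik}\,\p_iX_k=-\int F\cdot X_ip_i+\mathcal R(X),
\end{equation}
where $|\mathcal R(X)|\ls\eps\|\nabla^2X\|_\infty\int_{\T}e_0$ for periodic $X$, and $|\mathcal R(X)|\ls\eps\theta$ for $X=(x-x_0)\varphi_\rho$.

\begin{proof}[Proof of Lemma \ref{key}(a)]
Take $x_0=0$ and $X=x\varphi_\rho$. Then $\p_iX_k=\varphi_\rho\delta_{ik}-a_ia_k$, where
\[
a=\sqrt6\,\rho^{-1}(1+|x|^2/\rho^2)^{-2}x,\qquad|a|^2=\rho\,\p_\rho\varphi_\rho .
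\]
For $\Theta(\rho)=\rho^{-1}\int\varphi_\rho\mathcal E$, identity \eqref{stress} reads
\begin{equation}\label{poho}
\rho\,\Theta'=2\vartheta+\frac1\rho\int\big(|a|^2\mathcal E-a_ia_k\mathsf T_{ik}\big)+\frac1\rho\int F\cdot X_ip_i+O\Big(\frac\eps\rho\theta\Big).
\end{equation}
The first integrand equals
\[
\frac\beta2\sum_{i<k}(a_ip_k-a_kp_i)\cdot(a_iP_\eps*p_k-a_kP_\eps*p_i)+\beta\,(a_ip_i)\cdot(a_kN_\eps*p_k).
\]
By \eqref{comm} we may move $a$ inside the convolutions at the cost $O(\eps\theta)$. The resulting integrals are nonnegative by \eqref{signs}. The force term in \eqref{poho} is bounded by
\[
\Big(\int\varphi_\rho^{2/3}|F|^2\Big)^{1/2}(\rho\theta)^{1/2}\ls(\Lambda\lambda\rho\theta)^{1/2}\le\rho^{1/4}(\theta+\Lambda\lambda\sqrt\rho).
\]

Next, $|\Theta|\ls\theta$ by \eqref{comm}. Conversely, \eqref{signs} and \eqref{comm} with the multiplier $\varphi_\rho^{1/2}$ give
\[
\Theta\ge\vartheta+\frac c\rho\int\varphi_\rho|K_\eps*\nabla u|^2-C\frac\eps\rho\theta .
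\]
Since $h=\beta K_\eps*u+\eps^2F$, we have $|\nabla u|\ls|K_\eps*\nabla u|+\eps^2|\nabla F|$. It follows that $\Theta\ge(c-C\eps/\rho)\theta-C\Lambda\lambda\eps^2/\rho$. If $C_0$ is large, then $\cM_0:=\Theta+\Lambda\lambda\sqrt\rho\sim\theta+\Lambda\lambda\sqrt\rho$, and
\[
\rho\,\cM_0'\ge2\vartheta-C(\eps/\rho+\rho^{1/4})\cM_0 .
\]
The function $\cM=\exp(4C\rho^{1/4}-C\eps/\rho)\cM_0$ has the required properties. Finally $\theta\ls\cM(x_0,1)\ls\Lambda\lambda$.
\end{proof}

\subsection{Higher-order derivatives}
\begin{proof}[Proof of Lemma \ref{key}(b)]
By \eqref{signs}, $\hat K/\hat N$ is the Fourier transform of a Schwartz function $S$. From \eqref{ell2},
\[
\eps\Delta h=S_\eps*\big(\eps^{-1}V'(u)-\eps F\big)+\eps^3\Delta F .
\]
Hence $\eps^2\int\varphi_\rho|\Delta h|^2\ls\rho\vartheta+\eps^2\Lambda\lambda$. Integration by parts and the boundedness of $h$ give
\[
\int\varphi_\rho\big(|\nabla^2h|^2+|\nabla h|^4\big)\ls\int\varphi_\rho|\Delta h|^2+\rho^{-2}\int\varphi_\rho|\nabla h|^2 .
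\]
The last term is $\ls\Lambda\lambda/\rho$ by (a). As $|\nabla^2u|\ls|\nabla^2h|+|\nabla h|^2$, this controls the second and third terms of $q$. For the fourth, differentiate \eqref{ell}:
\[
V''(u)\nabla u=\beta(K_\eps*\nabla u-\nabla u)+\eps^2\nabla F .
\]
The weighted norm of the bracket is bounded by that of $\eps\nabla^2u$.
\end{proof}

Let $\bar u(x)$ be a measurable choice of a point of $\cN$ nearest to $u(x)$, and let $Y^\top$ be the projection of $Y\in E$ onto $T_{\bar u}\cN$. By \eqref{vacuum} and $|\nabla u|\ls\eps^{-1}$,
\begin{equation}\label{tang}
|u-\bar u|+|h-\beta\bar u|\ls\eps\sqrt w,\qquad|p_i-p_i^\top|\ls|V''(\bar u)p_i|\ls\sqrt q .
\end{equation}

\subsection{Vanishing of the potential energy}
Part (c) plays the role that the vanishing of the discrepancy plays for the Allen--Cahn equation \cite{Il}.

\begin{proof}[Proof of Lemma \ref{key}(c)]
Fix a large number $\ell$. Let $\mathcal B=\{\eps^2e_0\ge\ell^{-4}\}$ and $\mathcal B'=\{\dist(\cdot,\mathcal B)\le2\ell\eps\}$.

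\step{Step 1. Near $\mathcal B$.}
Let $x\in\mathcal B'$. The function $\eps^2e_0$ has Lipschitz constant $\ls\eps^{-1}$, so $\cM(x,C_0\eps)\ge c_\ell>0$. By (a), for $\eps$ small depending on $\ell$ and $\Lambda$,
\[
\int_{C_0\eps}^{\sqrt\eps}\frac{\vartheta}{\cM}\,\frac{d\rho}\rho\ls\log\frac{C\Lambda\lambda}{c_\ell}\ls\log\lambda .
\]
On this range $\cM\ge c_\ell$ and $\Lambda\lambda\sqrt\rho\to0$, so $\cM\ls\theta$. Hence $\vartheta\ls\lambda^{-1}(\log\lambda)\,\theta$ for some $\rho$. The weight $\varphi_\rho$ is a superposition of indicator functions of balls centred at $x$. So some such ball $B$ satisfies
\[
\int_Bw\ls\frac{\log\lambda}\lambda\int_Be_0 .
\]
If one of these balls has radius at least $2$, periodicity gives $\int_{\T}w\ls\Lambda\log\lambda$. Otherwise we apply the Besicovitch covering theorem. In both cases $\int_{\mathcal B'}w\ls\Lambda\log\lambda$.

\step{Step 2. Away from $\mathcal B$.}
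Choose $0\le\chi\le1$ equal to $1$ off $\mathcal B'$ and to $0$ within distance $\ell\eps$ of $\mathcal B$, with $|\nabla\chi|\le(\ell\eps)^{-1}$. On its support $|V'(u)|^2\gtrsim V(u)$. Testing \eqref{ell} with $\chi V'(u)$ gives
\[
\int\chi w\ls\int\chi F\cdot V'(u)-\frac\beta2\iint K(z)\,\delta_zu\cdot\Big[\chi\,\delta_z(V'(u))+\delta_z\chi\;V'(u(x+\eps z))\Big]dz\,dx .
\]
The first integral is $O(\eps\Lambda\lambda)$, and the term with $\delta_z\chi$ is $O(\Lambda\lambda/\ell)$.

If $\chi(x)>0$ and $|z|\le\ell$, the chord from $u(x)$ to $u(x+\eps z)$ lies within $C/\ell$ of $\cN$. There $V''\ge-C/\ell$, so $\delta_zu\cdot\delta_z(V'(u))\ge-C|\delta_zu|^2/\ell$. For $|z|>\ell$ we use $|V''|\le C$ and $\int_{|z|>\ell}|z|^2K\ls1/\ell$. Since $\|\delta_zu\|_{L^2}\le|z|\|\nabla u\|_{L^2}$, we obtain $\int\chi w\ls(\eps+\ell^{-1})\Lambda\lambda$. Let $\eps\to0$ and then $\ell\to\infty$.
\end{proof}

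\subsection{Small energy excludes vortices}
We now consider (XY). The argument adapts the Hodge decomposition proof of $\eta$-ellipticity in \cite{BBO}. Let $\mathsf a$ be smooth with $\mathsf a(s)=1/s$ for $s\ge s_*^2/4$, and put $j=\mathsf a(|u|^2)\,u\times\nabla u$. By \eqref{tang},
\begin{equation}\label{j1}
p_i=j_i\bar u^\perp+O(\sqrt q),\qquad j=s_*^{-2}u\times\nabla u+O(\sqrt q).
\end{equation}
Where $|u|>s_*/2$, the field $j$ is locally the gradient of the phase, so $\curl j=0$. Elsewhere $w\gtrsim\eps^{-2}$. Thus $|\curl j|\ls w$ everywhere.

Since $u\times V'(u)=0$, equation \eqref{ell} gives
\[
-\beta^{-1}u\times F=\eps^{-2}u\times K_\eps*u=\dv J,\qquad J(x)=\frac12\int\!\!\int_0^1K(z)\,z\,(u\times\delta_zu)(x-s\eps z)\,ds\,dz .
\]
By Taylor's formula, $J-\kappa\,u\times\nabla u$ is bounded by a rapidly weighted average of translates of $\eps(|\nabla^2u|+|\nabla u|^2)$. With $Q=j-J/(\kappa s_*^2)$ we therefore have
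\begin{equation}\label{j2}
\dv j=F_1+\dv Q,\qquad F_1=-\frac{u\times F}{\beta\kappa s_*^2},\qquad\int\varphi_\rho|Q|^2\ls\int\varphi_\rho q .
\end{equation}

\begin{proof}[Proof of Lemma \ref{key}(d)]
Fix $\tau\in(0,\frac14)$. We omit $x_0$ and take $\eps$ small depending on $\Lambda,\tau,\eta$. Averaging with respect to $d\rho/\rho$ and using (a), we find $\rho\in[\eps^{1/2},\eps^{1/4}]$ such that
\begin{equation}\label{scale}
\vartheta(\rho)+\cM(\rho)-\cM(\tau\rho)\le C_\tau\eta .
\end{equation}
By (b), also $\int\varphi_\rho q\le C_\tau\eta\rho$. Define on $\R^3$
\[
j'=\curl(-\Delta)^{-1}(\mathbf 1_{B_\rho}\curl j),\qquad j''=-\nabla(-\Delta)^{-1}\big(\mathbf 1_{B_\rho}F_1+\dv(\mathbf 1_{B_\rho}Q)\big).
\]
Then $j-j'-j''$ is harmonic in $B_\rho$. By the Sobolev inequality and \eqref{j2},
\[
\|j''\|_{L^2}^2\ls\rho^2\Lambda\lambda+\int_{B_\rho}|Q|^2\le C_\tau\eta\rho .
\]
For $x\in B_\rho$, part (a) and $w\ls\eps^{-2}$ give
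\[
\int_{B_\rho}\frac{w(y)}{|x-y|}dy\ls1+\int_{C_0\eps}^\rho\vartheta(x,s)\frac{ds}s\ls1+\cM(x,\rho)\ls1+\cM(\rho).
\]
Since $\|j'\|_{L^2}^2\ls\iint_{B_\rho\times B_\rho}w(x)w(y)|x-y|^{-1}$, we conclude that
\[
\int_{B_\rho}\big(|j'|^2+|j''|^2+q\big)\le\rho\,\delta,\qquad\delta:=C_\tau\eta\,(1+\cM(\rho)).
\]
In $B_{\rho/2}$ the square of the harmonic part is therefore $\ls\rho^{-2}(\cM(\rho)+\delta)$. Also $e_0\ls|j|^2+q$ by \eqref{j1}, and $\varphi_{\tau\rho}\ls\tau^6\varphi_\rho$ outside $B_{\rho/2}$. Hence $\cM(\tau\rho)\ls\tau^2\cM(\rho)+\delta/\tau$. Together with \eqref{scale} this gives
\[
\cM(\rho)\le C\tau^2\cM(\rho)+C_\tau\eta\,(1+\cM(\rho)).
\]
Choosing first $\tau$ and then $\eta$ small, we get $\cM(C_0\eps)\le\cM(\rho)\le C_\tau\eta$. On the other hand, $|u(x_0)|\le s_*/2$ and $|\nabla u|\ls\eps^{-1}$ would imply $\cM(C_0\eps)\ge c>0$. This is impossible if $\eta$ is small.
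\end{proof}

\section{Convergence to the Brakke Flow}\label{s4}

\subsection{Compactness}
By \eqref{local} and \eqref{bound}, the functions $t\mapsto\int\chi\,d\mu_t^\eps$ have uniformly bounded variation. Helly's theorem gives a subsequence along which $\mu_t^\eps\rightharpoonup\mu_t$ for all $t$.

The times that are not $\Lambda$-regular have measure $\ls1/\Lambda$, and $\int w\ls\lambda$ at all times. So Lemma \ref{key}(c) gives $\int_0^T\!\int w=o(\lambda)$. Part (b), with $\rho=1$ and $\Lambda=1+\lambda^{-1}\int(e+D)$, then gives
\begin{equation}\label{qsmall}
\int_0^T\!\!\int q=o(\lambda).
\end{equation}
Let $\|\cdot\|$ be the norm of $L^2((0,T)\times\T)$, and write $v\approx v'$ if $\|v-v'\|=o(\sqrt\lambda)$. By \eqref{qsmall}, \eqref{signs}, and the identities $h=\beta u+V'(u)$ and $m=u+\eps^2g$,
\begin{equation}\label{approx}
\begin{gathered}
N_\eps*p_i\approx\kappa p_i,\qquad P_\eps*p_i\approx0,\qquad\nabla h\approx\beta\nabla u,\\
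\|\delta_zm-z_ip_i\|\le(1+|z|^2)\,o(\sqrt\lambda).
\end{gathered}
\end{equation}
The potential part of $e$ equals
\[
\eps^{-2}\Big(\int f\log\frac f{M_h}\,d\omega+V(u)+V'(u)\cdot(m-u)-\frac\beta2|m-u|^2\Big)\ls w+\eps^2D .
\]
As $\int Kz_iz_k=2\kappa\delta_{ik}$, it follows that
\begin{equation}\label{equi}
\int_0^T\!\!\int\Big|e-\frac{\beta\kappa}2|\nabla u|^2\Big|=o(\lambda).
\end{equation}
The same proof gives the fixed-time versions of \eqref{qsmall}--\eqref{equi} at $\Lambda$-regular times, for fixed $\Lambda$.

Along a further subsequence we define $A$, $H$ and $\mathcal D$ by the limits of space-time measures
\[
\frac{\beta\kappa}\lambda\,p_i\cdot p_k\rightharpoonup(\delta_{ik}-A_{ik})\,d\mu_tdt,\qquad
\frac1\lambda F\cdot p_i\rightharpoonup H_i\,d\mu_tdt,\qquad\frac D\lambda\rightharpoonup\mathcal D .
\]
By \eqref{equi}, $I-A$ is nonnegative with trace $2$. The Cauchy--Schwarz inequality shows that the second limit has the stated form, with $H\in L^2(d\mu_tdt)$. By \eqref{approx}, $\mathsf T/\lambda\rightharpoonup A\,d\mu_tdt$. Thus \eqref{stress} gives $\dv(A\mu_t)=H\mu_t$ for a.e.\ $t$.

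\subsection{The mobility}
\begin{lemma}\label{mob}
Let $Y=Y^\eps(t,x)\in E$ vanish near $t=0$ and $t=T$. Assume that $\|Y\|\ls\sqrt\lambda$ and $|Y|\ls\eps^{-1}$, and that $\eps\nabla Y\approx0$, $\eps^2\p_tY\approx0$ and $Y\approx Y^\top$. Then
\[
\iint F\cdot Y=-b\beta^2\iint\p_tm\cdot Y+o(\lambda),\qquad\iint F\cdot Y\le\beta\sqrt b\iint\sqrt D\,|Y|+o(\lambda).
\]
\end{lemma}

\begin{proof}
We have $K_\eps*Y\approx Y$, so $\iint F\cdot Y=\beta\iint g\cdot Y+o(\lambda)$. By \eqref{tang},
\[
|\mathsf B(h)Y-bY|\ls\sqrt w+|Y-Y^\top|,
\]
so $\mathsf B(h)Y\approx bY$. Definition \ref{GCI} and \eqref{kin2} give
\begin{equation}\label{gci}
g=-\eps^{-2}\int f\cL_h\psi_h\,d\omega=\int f\,\zeta\cdot\nabla_\omega\psi_h\,d\omega=-\int\psi_h\,\p_tf\,d\omega+O(|r|).
\end{equation}
Let $\Xi=\int(f-M_h)\psi_h\,d\omega$, which is $O(\eps^2\sqrt D)$. Since $\p_tM_h=((\Phi-u)\cdot\p_th)M_h$,
\[
g=-\mathsf B(h)\p_th-\p_t\Xi+O\big(\eps^2\sqrt D\,|\p_th|+|r|\big).
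\]
Multiply by $Y$ and integrate. After an integration by parts in time, the term with $\Xi$ is $o(\lambda)$. So is the error term. Hence
\[
\iint g\cdot Y=-b\iint\p_th\cdot Y+o(\lambda)=-b\beta\iint\p_tm\cdot Y+o(\lambda),
\]
which is the first claim. By the middle expression in \eqref{gci} and \eqref{point},
\[
|g\cdot Y|^2\le D\int f\,|\nabla_\omega(\psi_h\cdot Y)|^2d\omega\le D\big(\mathsf B(h)Y\cdot Y+C\eps\sqrt D\,|Y|\big).
\]
The last bracket differs from $b|Y|^2$ by $o(\lambda)$ in $L^1$. This proves the second claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}(i)]
By \eqref{bound}, \eqref{tang} and \eqref{qsmall}, Lemma \ref{mob} applies to $Y=X_ip_i$ for every smooth $X$ with compact support in $(0,T)\times\T$. The double integral in \eqref{local}, divided by $\lambda$, is bounded in $L^2(0,T)$. By \eqref{approx}, this term of \eqref{local} may be replaced by $-\beta\kappa\int\p_i\chi\,p_i\cdot\p_tm$. By the first claim of the lemma, its weak limit after division by $\lambda$ is $\gamma\int H\cdot\nabla\chi\,d\mu_t$. Thus
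\begin{equation}\label{limit}
\int\chi\,d\mu_t\,\Big|_{t_1}^{t_2}+\lim_{\eps\to0}\frac1\lambda\int_{t_1}^{t_2}\!\!\int\chi D=\int_{t_1}^{t_2}\!\!\int(\p_t\chi+\gamma H\cdot\nabla\chi)\,d\mu_t\,dt .
\end{equation}
Now take $Y=\chi X_ip_i$ with $X$ constant and $\chi\ge0$ compactly supported in time. Since $\gamma b\beta^2=\beta\kappa$,
\[
2\beta\sqrt b\,\sqrt D\,|X_ip_i|\le D/\gamma+\beta\kappa|X_ip_i|^2 .
\]
The second claim gives $\mathcal D\ge\gamma(2H\cdot X-X\cdot(I-A)X)\,d\mu_tdt$. Taking the supremum over $X\in\mathbb Q^3$, we find $\mathcal D\ge\gamma|H|_A^2\,d\mu_tdt$. With \eqref{limit} this proves \eqref{brakke}.
\end{proof}

\subsection{Rectifiability and the diffuse part}
Call a time $t$ \emph{good} if $\dv(A\mu_t)=H\mu_t$, if $\int|H|_A^2d\mu_t<\infty$, and if for some $\Lambda$ it is $\Lambda$-regular along a subsequence depending on $t$. By Fatou's lemma, almost every time is good. At a good time, Lemma \ref{key}(a) and the fixed-time version of \eqref{equi} give
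\begin{equation}\label{growth}
\mu_t(B_\rho(x))\ls\Lambda\rho,\qquad\rho\le1 .
\end{equation}
Write $\Theta^*(x)=\limsup_{\rho\to0}\mu_t(B_\rho(x))/\rho$. The next argument is from \cite{AS}.

\begin{lemma}\label{rank}
At a good time, for $\mu_t$-a.e.\ $x$ with $\Theta^*(x)>0$, the matrix $A(x)$ is the projection onto a line and $H(x)$ is normal to it. If $\mu_t$ is supported on a smooth embedded curve, this line is its tangent.
\end{lemma}

\begin{proof}
Let $x$ be a Lebesgue point of $A$ and $|H|$. By \eqref{growth}, along radii realizing $\Theta^*(x)$ the measures $\rho^{-1}\mu_t(x+\rho\,\cdot)$ subconverge to a measure $\tilde\mu\ne0$ with at most linear growth. Rescaling $\dv(A\mu_t)=H\mu_t$ gives $A(x)\nabla\tilde\mu=0$. So $\tilde\mu$ is invariant under translations in the range of $A(x)$. Linear growth forces this range to have dimension at most one, and $\tr A=1$ makes $A(x)$ a projection. Finiteness of $|H|_A$ makes $H$ normal. In the case of a curve, $\tilde\mu$ is supported on the tangent line.
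\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}(ii)]
Put $c=\beta\kappa s_*^2$ and $(\bj_0^\eps,\bj^\eps)=s_*^{-2}\lambda^{-1/2}\,u\times(\p_tu,\nabla u)$. Let $(\bj_0,\bj)$ be a weak limit in $L^2$.

\step{Step 1. The heat equation.}
We use the Jacobian estimate of Jerrard--Soner \cite[Theorem 5.2]{JS2}: if $U$ is a smooth bounded domain in any dimension and $v:U\to\R^2$ satisfies $\int_U|\nabla v|^2+\eps^{-2}(1-|v|^2)^2\ls\lambda$, then the functions $\p_iv\times\p_kv$ are bounded in the dual of $C_c^{0,1/2}(U)$. By \eqref{bound} it applies to $u/s_*$ locally in space-time. Hence $\curl\bj^\eps$ and $\p_t\bj^\eps-\nabla\bj_0^\eps$ tend to zero locally in that dual space. In the limit, $\curl\bj=0$ and $\p_t\bj=\nabla\bj_0$.

Apply Lemma \ref{mob} to $Y=\sqrt\lambda\,\chi u^\perp$, with $\chi$ smooth and compactly supported in time. The term $u\times\p_t(m-u)=\eps^2u\times\p_tg$ tends to zero in distributions. Using \eqref{j1} and \eqref{j2}, we obtain $c\dv\bj=b\beta^2s_*^2\bj_0$. That is, $\bj_0=\gamma\dv\bj$. So $\p_t\bj=\gamma\Delta\bj$, and $\bj$ is smooth for $t>0$.

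For smooth $X(x)$, the functions $t\mapsto\int\bj^\eps\cdot X$ are bounded. Their derivatives are relatively compact in $H^{-1}_{\rm loc}(0,T)$, because $H^1\subset C^{0,1/2}$ in one dimension. So they converge in $L^2_{\rm loc}$. Along a subsequence, $\bj^\eps(t)\rightharpoonup\bj(t)$ for a.e.\ $t$.

\step{Step 2. The concentrated part.}
Define $\nu_t=\mu_t-\frac c2|\bj|^2dx$. Let $t$ be good for the subsequence of Step 1, with $\bj^\eps(t)\rightharpoonup\bj(t)$, and argue along its $\Lambda$-regular subsequence. By \eqref{j1} and the fixed-time version of \eqref{equi}, $\nu_t$ is the limit of $\frac c2|\bj^\eps-\bj|^2dx$. In particular $\nu_t\ge0$.

Suppose $\Theta^*(x_0)<\eta'$. Writing $\varphi_\rho$ as a superposition of balls and using \eqref{growth} and periodicity for domination, we find $\limsup_{\rho\to0}\rho^{-1}\int\varphi_\rho\,d\mu_t\ls\eta'$. So there is a fixed small $\rho$ with $\cM(x,\rho)\ls\eta'\lambda$ for all $x\in B_\rho(x_0)$ and all small $\eps$. If $\eta'$ is small, depending only on $K$ and $\beta$, Lemma \ref{key}(a),(d) gives $\curl j=0$ in $B_\rho(x_0)$. By \eqref{j2}, $\dv j/\sqrt\lambda$ is relatively compact in $H^{-1}$. Thus $\bj^\eps(t)$ converges strongly in $L^2_{\rm loc}(B_\rho(x_0))$, and $x_0\notin\supp\nu_t$.

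We have shown that $\Theta^*\ge\eta'$ on $\supp\nu_t$. By the Vitali covering lemma this closed set has finite length. In particular $\nu_t$ is singular with respect to $dx$.

\step{Step 3. Decoupling.}
The space-time limit of $c(\bj^\eps-\bj)\otimes(\bj^\eps-\bj)$ is $(I-A)\,d\mu_tdt-c\,\bj\otimes\bj\,dx\,dt$. It is nonnegative with trace $2\,d\nu_tdt$, so it is singular. Hence, for a.e.\ $t$,
\[
A\mu_t=c\big(\tfrac12|\bj|^2I-\bj\otimes\bj\big)dx+A\nu_t,\qquad H\mu_t=-c\,\bj\dv\bj\,dx+\dv(A\nu_t).
\]
Thus $\dv(A\nu_t)$ is a measure supported on a Lebesgue null set, and so it equals $H\nu_t$. By Lemma \ref{rank}, $(\nu_t,A)$ is a $1$-varifold. It has bounded first variation and positive upper density almost everywhere. Such a varifold is rectifiable by Allard's theorem \cite[5.5]{Al}. Moreover $|H|_A=|H|$ holds $\nu_t$-a.e.

The same formulas show that the absolutely continuous part of $|H|_A^2\mu_t$ is $c(\dv\bj)^2dx$; here we use $\dv\bj=0$ a.e.\ on $\{\bj=0\}$. Since $\p_t\bj=\gamma\nabla\dv\bj$, the measure $\frac c2|\bj|^2dx$ satisfies \eqref{brakke} with equality for $t_1>0$. Subtracting, we obtain \eqref{brakke} for $\nu_t$. Finally, letting $t_2\downarrow t_1$ through the times of Step 2 shows that $\nu_{t_1}\ge0$ for every $t_1\in(0,T)$.
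\end{proof}

\section{Convergence to Smooth Flows}\label{s5}

We need the lower bound of Jerrard \cite{Je} and Sandier \cite{Sa}; see \cite{Ca} for the projective plane. We recall the proof in the form used here. Put $W(v)=\frac12|\nabla v|^2+\eps^{-2}\dist(v,\cN)^2$, with tangential derivatives when $v$ is restricted to a curve or a surface.

\begin{lemma}\label{lower}
Let $U$ be a disc and let $v^\eps:\overline U\to E$ be uniformly bounded Lipschitz maps with $\int_{\p U}W(v^\eps)\ls\lambda$. Then $\dist(v^\eps,\cN)\to0$ uniformly on $\p U$. If the boundary loops are nontrivial, then $\liminf\lambda^{-1}\int_UW(v^\eps)\ge L_*^2/(4\pi)$.
\end{lemma}

\begin{proof}
The first claim follows from $|\nabla\dist(v,\cN)^2|\ls\eps W(v)$. For the second we may assume $\int_UW\ls\lambda$. Extend $v$, constantly along rays, to a collar of width $1/\lambda$. This costs energy $O(1)$. Fix a small $\delta>0$. By the coarea formula, the set $\{\dist(v,\cN)\ge\delta\}$ is covered by finitely many disjoint discs of total radius $C_\delta\eps\lambda$. Outside them the projection $\bar v$ of $v$ onto $\cN$ satisfies $|\nabla\bar v|\le(1+C\delta)|\nabla v|$.

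Dilate the discs by a common factor, merging those that touch without changing the total radius, until the total radius is $1/(4\lambda)$. At each stage some boundary circle carries a nontrivial loop. If its radius is $s$, the integral of $\frac12|\nabla\bar v|^2$ over it is at least $L_*^2/(4\pi s)$. Summing over the annuli gives the lower bound $(1-C\delta)\frac{L_*^2}{4\pi}\log\frac{c_\delta}{\eps\lambda^2}-O(1)$. Let $\eps\to0$ and then $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
It suffices to identify each limit given by Theorem \ref{thm1}.

\step{Step 1. Localization.}
We use the weighted energy method of \cite{JS1,Lin}. Let $\chi_0$ be smooth, equal to $\frac12\dist(x,\Gamma_t)^2$ near $\Gamma_t$, and positive elsewhere. Near $\Gamma_t$ put $z=\nabla\chi_0$. Then $\p_t\chi_0=-\gamma\bk\cdot z$. The Hessian of $\chi_0$ is the identity on the normal plane and has the tangential eigenvalue $-\bk\cdot z/(1-\bk\cdot z)$. Since $A\le I$ and $\tr A=1$, the product $A:\nabla^2\chi_0$ is at least this eigenvalue. Hence $\p_t\chi_0-\gamma A:\nabla^2\chi_0\le C\chi_0$ everywhere.

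We have $\int H\cdot\nabla\chi_0\,d\mu_t=-\int A:\nabla^2\chi_0\,d\mu_t$. So \eqref{limit} and Gronwall's lemma give $\int\chi_0\,d\mu_t=0$ for all $t$, and $\iint\chi_0D=o(\lambda)$. As $|\p_tu|^2\ls K_\eps*(D+|r|^2)$,
\begin{equation}\label{away}
\supp\mu_t\subset\Gamma_t,\qquad\int_0^T\!\!\int\chi_0\,(e_0+|\p_tu|^2)=o(\lambda).
\end{equation}

\step{Step 2. Upper bound.}
At a good time, \eqref{growth} shows that $\mu_t=\varpi\,\len{\Gamma_t}$ with $\varpi$ bounded. By Lemma \ref{rank}, $A$ is the tangent projection and $H$ is normal. Testing $\dv(A\mu_t)=H\mu_t$ with tangential fields shows that $\varpi$ is constant on each component. Then $H=\bk$.

Fix a component, with length $L(t)$ and mass $\mathsf m(t)$. We have $L'=-\gamma\int|\bk|^2$. So \eqref{brakke} gives $\mathsf m(t_2)-\mathsf m(t_1)\le\int_{t_1}^{t_2}\mathsf mL'/L$. Thus $\mathsf m/L$ is nonincreasing, and $\varpi\le\sigma$ by (a).

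\step{Step 3. Lower bound.}
Fix a good time $t_0>0$, its regular subsequence, and a short arc $\mathcal I$ of $\Gamma_{t_0}$ with arclength parameter $s$. Follow the arc back to $t=0$, and use smooth polar coordinates $(\rho,\alpha)$ in its normal planes. For $\rho\in[\rho_0,2\rho_0]$, with $\rho_0$ small, each pair $(s,\rho)$ defines a cylinder in space-time with coordinates $(t,\alpha)$.

By \eqref{away} and Fubini's theorem, we can pass to a subsequence and fix $\rho$ so that the following holds for a.e.\ $s$: the integrals of $W(u)$ over the cylinder and over its two boundary circles are $o(\lambda)$. Cut the cylinder along a line $\alpha=\alpha_\eps$ on which the integral is at most $\lambda$. The resulting rectangle is bi-Lipschitz to a disc. By Lemma \ref{lower} its boundary loop is trivial for small $\eps$. So the loops at $t=0$ and $t=t_0$ are freely homotopic, and the latter is nontrivial by (b).

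Now apply Lemma \ref{lower} to the normal discs of radius $\rho$ at time $t_0$, and integrate in $s$ using Fatou's lemma. At this time $\lambda^{-1}\beta\kappa W(u)\,dx\rightharpoonup\mu_{t_0}$. The Jacobian of the tubular coordinates equals $1$ on $\supp\mu_{t_0}$. We obtain $\varpi|\mathcal I|\ge\beta\kappa\frac{L_*^2}{4\pi}|\mathcal I|=\sigma|\mathcal I|$.

Hence $\mu_t=\sigma\len{\Gamma_t}$ at all good times $t>0$. For any $t\in[0,T)$, inequality \eqref{brakke} with good times decreasing to $t$ gives $\mu_t\ge\sigma\len{\Gamma_t}$. Good times increasing to $t$, or (a) if $t=0$, give the reverse inequality.
\end{proof}

\section{The Limit from the Particle System}\label{s6}

Given a trajectory of the spins, let $f$ solve the \emph{linear} equation
\[
\eps^2\p_tf=\cL_{h_n}^*f,\qquad f|_{t=0}=f_0^\eps .
\]
Define $m$ and $h$ from $f$ as in \eqref{kin}. Then $f$ solves \eqref{kin} exactly, with the random field $r=\eps^{-2}(h_n-h)$.

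\begin{lemma}\label{fluct}
Uniformly in $t\ge0$ and $x\in\T$, $\;\mathbb E\big(|h_n-h|^2+\eps^2|\nabla(h_n-h)|^2\big)\ls R^{-3}$.
\end{lemma}

\begin{proof}
Fix $(t_1,x_0)$. Use the variables $s=t/\eps^2$ and $y=(x-x_0)/\eps\in\R^3$, and put $s_1=t_1/\eps^2$. Let $\pi_s=R^{-3}\sum\delta_{(y_i,\omega_i(s))}$, where the sum is over the periodically repeated lattice of mesh $1/R$. We must estimate $\langle\pi_{s_1}-f(s_1),G(y)\Phi(\omega)\rangle$ for $G=K$ and $G=\p_lK$.

\step{Step 1. The backward equation.}
For each $y$ solve $\p_s\phi+\cL_{h_n}\phi=0$ with $\phi(s_1)=\Phi$. Every derivative of $h_n$ in $y$ has a deterministic bound. By the parabolic Harnack inequality on $\Sigma$, the oscillation in $\omega$ of any solution of this equation contracts by a fixed factor in unit time. By parabolic regularity, all its derivatives in $\omega$ then decay exponentially. A derivative of $\phi$ in $y$ solves the same equation, with a source containing only $\omega$-gradients of lower derivatives in $y$. By Duhamel's formula and induction, for every $l$,
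\begin{equation}\label{back}
\|\phi(s)\|_{C^l_{y,\omega}}\le C_l,\qquad\|\nabla_\omega\phi(s)\|_{C^l_{y,\omega}}+\|\p_s\phi(s)\|_{C^l_{y,\omega}}\le C_le^{-c_l(s_1-s)} .
\end{equation}
The function $\phi$ is not adapted, but these constants are deterministic.

\step{Step 2. The martingale.}
Let $\mathcal X$ be the Hilbert space of functions $v$ with $(1+|y|^2)^2v\in H^4(\R^3\times\Sigma)$. Evaluation of $v$ or $\nabla_\omega v$ at $(y,\omega)$ has norm $\ls(1+|y|^2)^{-2}$ in $\mathcal X'$. Let $a_i$ be the sum of this weight over the periodic copies of spin $i$. Then $a_i\ls1$ and $\sum_ia_i\ls R^3$. By It\^o's formula,
\[
\cZ_s=\pi_s-f(0)-\int_0^s\cL_{h_n}^*\pi_{s'}\,ds'
\]
is a martingale in $\mathcal X'$. Its increments vanish on functions independent of $\omega$. The initial spins are independent, and so are the driving noises. Since $R^{-6}\sum_ia_i^2\ls R^{-3}$,
\begin{equation}\label{mart}
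\mathbb E\|\cZ_0-\mathbb E\cZ_0\|_{\mathcal X'}^2\ls R^{-3},\qquad\mathbb E\|\cZ_{s_1}-\cZ_s\|_{\mathcal X'}^2\ls R^{-3}(s_1-s).
\end{equation}

\step{Step 3. Duality.}
The distribution $U=\pi-f-\cZ$ satisfies $\p_sU=\cL_{h_n}^*(U+\cZ)$ and $U(0)=0$ pathwise. Hence $\frac d{ds}\langle U,G\phi\rangle=-\langle\cZ,G\p_s\phi\rangle$, and
\[
\langle\pi_{s_1}-f(s_1),G\Phi\rangle=\langle\cZ_0,G\phi(0)\rangle+\langle\cZ_{s_1}-\cZ_0,G\phi(0)\rangle+\int_0^{s_1}\langle\cZ_{s_1}-\cZ_s,G\p_s\phi\rangle\,ds .
\]
In the second term we may subtract from $\phi(0)$ its mean over $\Sigma$. By \eqref{back} and \eqref{mart}, the last two terms have $L^2(\mathbb P)$ norm $\ls R^{-3/2}$. So does $\langle\cZ_0-\mathbb E\cZ_0,G\phi(0)\rangle$. Finally, $\langle\mathbb E\cZ_0,G\phi(0)\rangle$ is the error of the midpoint rule for $y\mapsto G\int f_0^\eps\phi(0)\,d\omega$. By \eqref{back} and the bounds on $\nabla_x^lf_0^\eps$, it is $O(R^{-2})$.
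\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Since $R^3\ge\eps^{-4}$, Lemma \ref{fluct} gives
\[
\mathbb E\big(\|r\|^2+\|\nabla(h_n-h)\|^2\big)\ls1 .
\]
Along a deterministic subsequence, the quantity inside the expectation is almost surely $o(\lambda)$. For each such realization \eqref{data} holds, so Theorem \ref{thm1} applies to $f$. By \eqref{approx} and \eqref{equi}, $\varrho^\eps-\mu_t^\eps\,dt$ tends to zero in total variation. This proves the first assertion. Under the additional assumptions, Theorem \ref{thm2} identifies the limit. Every sequence then has an almost surely convergent subsequence with this limit, which is convergence in probability.
\end{proof}

\section{Conclusions}

We have derived the curvature law for vortex and disclination lines from mean-field kinetic equations and from spin systems with Kac interaction, with the coefficients \eqref{coef}. For rotators the limit is a rectifiable Brakke flow at all times. For the Doi--Onsager model we identify the limit completely for well-prepared data while the flow is smooth. After singularities we obtain only the generalized flow of Theorem \ref{thm1}(i), because Lemma \ref{key}(d) uses the phase of a map into the circle. We make no claim that the limiting density is an integer multiple of $\sigma$, or that the exponent $7/4$ in the particle limit is optimal. Anisotropic kernels and the coupling to a fluid are not treated.

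\appendix
\section{The Stress Tensor of the Nonlocal Energy}\label{app}

We prove \eqref{stress}. Write $\equiv$ for equality up to a constant times
\[
\eps\iint\big(|z|N(z)+|z|^2|\nabla N(z)|\big)\Big(\sup_{B_{\eps|z|}(x)}|\nabla^2X|\Big)|\nabla u(x)|\,|\nabla u(x+\eps z)|\,dz\,dx .
\]
This quantity obeys the bounds claimed for $\mathcal R(X)$. For $X=(x-x_0)\varphi_\rho$ we use $|\nabla^2X|\ls\varphi_\rho/\rho$.

Testing \eqref{ell2} with $X_kp_k$ gives
\begin{equation}\label{A1}
\int F\cdot X_kp_k=-\int w\dv X+\beta\int\p_iX_k\;p_k\cdot N_\eps*p_i+\beta\mathcal J,\qquad\mathcal J=\int X_k\,\p_kp_i\cdot N_\eps*p_i .
\end{equation}
Integrate by parts and use that $\nabla N$ is odd:
\[
\mathcal J=-\int\dv X\;p_i\cdot N_\eps*p_i-\frac12\iint\big(X_k(x)-X_k(y)\big)\,\p_kN_\eps(x-y)\;p_i(x)\cdot p_i(y)\,dy\,dx .
\]
Let $Z=zN$, so that $z_l\p_kN=\p_kZ_l-\delta_{kl}N$. A Taylor expansion of $X$ at $x$ yields
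\[
\mathcal J\equiv-\frac12\int\dv X\;p_i\cdot N_\eps*p_i-\frac12\int\p_lX_k\;p_i\cdot(\p_kZ_l)_\eps*p_i .
\]
Put $Y_{il}=\eps(Z_l)_\eps*p_i=(\p_iZ_l)_\eps*u$. Since $N$ is radial, $Y_{il}=Y_{li}$. Therefore
\[
(\p_kZ_l)_\eps*p_i=\p_kY_{il},\qquad\p_iY_{il}=P_\eps*p_l .
\]
Two integrations by parts and $\p_kp_i=\p_ip_k$ give
\[
\int\p_lX_k\;p_i\cdot\p_kY_{il}=\int\p_lX_k\;p_k\cdot\p_iY_{il}+\int\big(\p_i\p_lX_k\;p_k-\p_k\p_lX_k\;p_i\big)\cdot Y_{il}.
\]
The last integral is $\equiv0$. Hence
\[
\mathcal J\equiv-\frac12\int\dv X\;p_i\cdot N_\eps*p_i-\frac12\int\p_lX_k\;p_k\cdot P_\eps*p_l .
\]
Substituting in \eqref{A1} proves \eqref{stress}. \qed

\end{document}
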